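\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Sparse Exceptional Sets for Traces of Thin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma<\SL_2(\Z)$ be the group of a cusped subsurface of a congruence surface, with critical exponent $\delta$ close to $1$. We prove that all but $O(N^\theta)$ admissible integers up to $N$ are traces of $\Gamma$, where $\theta\to0$ as $\delta\to1$. Under GRH the bound improves to $\exp((\log N)^\theta)$. The same holds for every linear form in the matrix entries.
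\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{History of the local-global problem}
Let $\Gamma$ be a subgroup or subsemigroup of $\SL_2(\Z)$ with critical exponent $\delta$. Fix a nonzero integer $2\times 2$ matrix $A$, and put
\[
\ell(\gamma)=\tr(\gamma A),\qquad D=\det A .
\]
An integer $t$ is \textbf{represented} if $t\in\ell(\Gamma)$, and \textbf{admissible} if $t\in\ell(\Gamma)\pmod q$ for every $q$. We study the exceptional set
\[
\mathfrak E(N)=\{t:\ |t|\le N,\ t\text{ is admissible but not represented}\}.
\]
When $A=I$, the represented integers are the traces, which encode the lengths of closed geodesics. When $D=0$, they are the values of a linear form on an orbit of $\Gamma$ in $\Z^2$, such as the denominators in Zaremba's conjecture.

For continued fraction semigroups with $\delta>1/2$, Bourgain and Kontorovich conjectured that there are only finitely many exceptions, both for denominators \cite{BK14} and for traces \cite{BK18}. The same question arises for any thin group. Most of what is known takes the form of density one theorems.
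\begin{itemize}
\item For orbits of thin groups with $\delta$ very close to $1$, a bound $N^{1-c}$ is proved in \cite{BK10}.
\item For Zaremba's problem, density one was proved in \cite{BK14}. It was extended to $\delta>5/6$ by Huang \cite{Hu} and to $\delta>(\sqrt{17}-1)/4$ by Kan \cite{Kan}. A power saving is obtained in \cite{MOW}.
\item For traces, Kontorovich and Zhang \cite{KZ} proved density one for groups with a parabolic element and large $\delta$. Theirs is the closest earlier result to ours.
\end{itemize}
Recent preprints of Shkredov \cite{Sh} and Zhang \cite{Zh} announce Zaremba's conjecture with a large absolute constant. They do not treat traces or thin groups, and we do not use them.

The exponent $1/2$ is a real barrier in this subject. Reciprocity laws can remove entire quadratic families of admissible integers. This was discovered for Apollonian packings in \cite{HKRS}, and for subsemigroups of $\SL_2(\Z)$ by Rickards and Stange \cite{RS}. We show that for a natural class of thin groups the exceptional set lies far below this barrier.

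Let $\Lambda$ be a congruence subgroup of $\SL_2(\Z)$. Let $\Gamma_0<\Lambda$ be finitely generated and non-elementary, and let $C\subset\HH$ be the convex hull of its limit set. We call $\Gamma_0$ a \textbf{subsurface group} of $\Lambda$ if
\begin{equation}\label{eq:embed}
\lambda C^\circ\cap C^\circ=\emptyset\qquad\text{for all }\lambda\in\Lambda\setminus\Gamma_0 .
\end{equation}
In other words, the interior of the convex core of $\Gamma_0$ embeds in $\Lambda\backslash\HH$. Such groups arise by cutting $\Lambda\backslash\HH$ along finitely many disjoint simple geodesics, closed or joining cusps, and keeping one piece.

\begin{theorem}\label{thm:main}
There are absolute constants $\delta_0<1$ and $C_0$ with the following property. Suppose that the group $\Gamma<\SL_2(\Z)$ contains a subsurface group $\Gamma_0$ of a congruence subgroup, and that $\Gamma_0$ has a parabolic element and critical exponent $\delta>\delta_0$. Then for every $A\ne0$ and every $\theta>C_0(1-\delta)$,
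\begin{equation}\label{eq:main1}
\#\mathfrak E(N)\ll N^{\theta}.
\end{equation}
If GRH holds for Dirichlet $L$-functions, or if $D=0$, then
\begin{equation}\label{eq:main2}
\#\mathfrak E(N)\ll\exp\big((\log N)^{\theta}\big).
\end{equation}
The implied constants depend on the groups, on $A$ and on $\theta$.
\end{theorem}

\begin{remark}
Once $\theta<1/d$, the bound \eqref{eq:main1} shows that no obstruction can remove all the values of a polynomial of degree $d$ from the admissible integers. In particular, for $\theta<1/2$ no quadratic family is missing.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} falls short of the local-global conjecture in three ways. We do not prove that the exceptional set is finite. We need a parabolic element, so finite alphabets are not covered. Finally, we need \eqref{eq:embed} for a congruence group $\Lambda$. This hypothesis enters the proof only through the spectral gap of \S\ref{sec:gap}. We have not tried to optimize $\delta_0$ or $C_0$.
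\end{remark}

The theorem has a geometric consequence, proved in Appendix \ref{app:cor}: a large cusped subsurface retains nearly all the lengths of the whole surface.

\begin{corollary}\label{cor:lengths}
Let $\Gamma$ be a subsurface group of a congruence subgroup $\Lambda$, with a parabolic element and critical exponent $\delta>\delta_0$. For every $\theta>C_0(1-\delta)$, all but $O(N^\theta)$ of the traces of $\Lambda$ in $[-N,N]$ are traces of $\Gamma$.
\end{corollary}

Appendix \ref{app:ex} gives such groups of infinite index, with $\delta$ arbitrarily close to $1$ and with at least one exceptional trace.

\subsection{Theorem \ref{thm:main}: sketch of proof}
Suppose that $\sm 1w01\in\Gamma$. If $\gamma A=\sm abcd$, then the whole progression $a+d+wc\Z$ is represented. Apart from a condition at finitely many primes, $t$ lies in this progression when
\[
a^2-ta+D\equiv0\pmod c .
\]
An exception must avoid all of these progressions. We use moduli $c$ that are essentially products of $k$ primes of size $y$, where $k$ is an absolute constant and $y$ is a power of $\log N$. The argument has two parts.

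First, suppose that the residues of $t$ modulo these primes are chosen independently, from any laws that are not too concentrated. We show that $t$ then falls in one of the progressions with a probability that is not too small. This is a multilinear estimate on the orbit. It rests on a spectral gap that is uniform over the intersections of $\Gamma_0$ with its rational conjugates.

Second, every large set of integers in $[-N,N]$ has a large subset on which the residues at $k$ typical primes are nearly independent. This is the pinning lemma of Montanari \cite{Mo} and Raghavendra--Tan \cite{RT}. The idea of Gallagher's larger sieve \cite{Ga} shows that these residues are also not too concentrated. Hence a large set of integers cannot consist of exceptions.

The congruence above has to be solvable. Say that a prime $p$ is \textbf{split} for $t$ if $x^2-tx+D$ has a nonzero root modulo $p$. Given $k$, $y$ and a modulus $W$, call $t$ \textbf{regular} if the following holds for each $1\le i\le k$ and each reduced class modulo $W$: at least one third of the primes of that class in $(2^{i-1}y,2^iy]$ are split for $t$.

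\begin{theorem}\label{thm:regular}
There is an absolute integer $k\ge10$ with the following property. Let $\Gamma$, $\Gamma_0$, $A$ be as in Theorem \ref{thm:main}, and suppose that
\begin{equation}\label{eq:eta}
1-\delta<\eta\le\eta_0:=\frac1{4800k^2}.
\end{equation}
Then there is a modulus $W$ such that, for fixed $\alpha\ge10k$ and $y=(\log N)^\alpha$, the number of regular elements of $\mathfrak E(N)$ is $O(\exp(y^{240k\eta}))$.
\end{theorem}

\begin{lemma}\label{lem:irregular}
Fix $k$, $W$ and $\alpha\ge10$, and let $y=(\log N)^\alpha$. At most $N^{4/\alpha+o(1)}$ integers $|t|\le N$ are not regular. Under GRH, or if $D=0$, their number is $O(\log N)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\delta_0=1-\eta_0$ and $C_0=2400k^2$. Choose $\eta$ satisfying \eqref{eq:eta} with $C_0\eta<\theta$. The choice $\alpha=1/(480k\eta)\ge10k$ gives
\[
\#\mathfrak E(N)\ll\exp\big((\log N)^{1/2}\big)+N^{1920k\eta+o(1)}\ll N^\theta .
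\]
Under GRH, or if $D=0$, the choice $\alpha=10k$ gives \eqref{eq:main2}.
\end{proof}

In \S\ref{sec:prelim} we list the results that we quote. The orbit is constructed in \S\ref{sec:orbit}, and the multilinear sum is introduced in \S\ref{sec:decomp}. Its main term is treated in \S\ref{sec:mainterm}, and its error term in \S\S\ref{sec:gap}--\ref{sec:error}. Theorem \ref{thm:regular} is proved in \S\ref{sec:sieve}, and Lemma \ref{lem:irregular} in \S\ref{sec:irregular}.

\section{Preliminaries}\label{sec:prelim}

Write $G=\SL_2(\R)$ and $U=\sm1101$. Let $\|\cdot\|$ be the Frobenius norm, and $\Gamma(L)$ the principal congruence subgroup of $\SL_2(\Z)$ of level $L$. Vectors are columns.

\subsection{Thin groups}
Let $S$ be a finite set of primes and $\Z_S=\prod_{p\in S}\Z_p$. The closure in $\SL_2(\Z_S)$ of a non-elementary subgroup of $\SL_2(\Z)$ is open \cite{MVW}.

Let $\Gamma_1<\SL_2(\Z)$ be finitely generated with critical exponent $\delta>1/2$. Then the bottom of the spectrum of $\Gamma_1\backslash\HH$ is $\delta(1-\delta)$, while it is $1/4$ if $\delta\le1/2$ \cite{Su}. Moreover, for large $R$, by \cite{LP},
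\begin{equation}\label{eq:LP}
\#\{\gamma\in\Gamma_1:\|\gamma\|\le R\}\asymp R^{2\delta}.
\end{equation}

For a fixed primitive $v\in\Z^2$ and any $z\ne0$ we have the elementary bound
\begin{equation}\label{eq:fibre}
\#\{\gamma\in\SL_2(\Z):\ \gamma v=z,\ \|\gamma\|\le R\}\ll_v R/|z| .
\end{equation}
Indeed, we may take $v=(1,0)$. Then $|z|\le R$, and the second column of $\gamma$ is determined modulo $z$.

\subsection{Spectral theory}
Selberg's theorem \cite{Se} states that
\begin{equation}\label{eq:selberg}
\int_{\Gamma(L)\backslash\HH}|\nabla f|^2\ge\frac3{16}\int_{\Gamma(L)\backslash\HH}|f|^2
\end{equation}
for every $L$ and every $f\in H^1(\Gamma(L)\backslash\HH)$ of mean zero.

Let $\pi$ be a unitary representation of $G$. Suppose that the Laplacian has spectrum in $[1/4000,\infty)$ on its $\mathrm{SO}(2)$-fixed vectors. Then smooth vectors satisfy
\begin{equation}\label{eq:decay}
|\langle\pi(x)f,f'\rangle|\ll\|x\|^{-6\kappa}\,\mathcal S(f)\mathcal S(f'),
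\end{equation}
where $0<\kappa<1/6$ and the implied constant are absolute. Here $\mathcal S$ is the Sobolev norm with one derivative along $\mathrm{SO}(2)$. See \cite{CHH} and \cite[\S9.1]{Ve}. Once and for all, we fix
\begin{equation}\label{eq:k}
k=\lceil10/\kappa\rceil .
\end{equation}

\subsection{Sieves}
The multiplicative large sieve \cite[Theorem 7.13]{IK} gives
\begin{equation}\label{eq:LS}
\sum_{f\le Q}\ \sideset{}{^*}\sum_{\chi\bmod f}\Big|\sum_{n\le X}b_n\chi(n)\Big|^2\le(Q^2+X)\sum_n|b_n|^2,
\end{equation}
where the star restricts the sum to primitive characters.

We also use Iwaniec's bound for Jacobsthal's problem \cite{Iw}. If one residue class is removed modulo each of $r\ge2$ primes, then every interval of length $C_1(r\log r)^2$ contains a surviving integer, where $C_1$ is absolute.

\section{Construction of the Orbit}\label{sec:orbit}

From now on, implied constants may depend on the groups, on $A$, on $\eta$ and on $\alpha$, except in \S\ref{sec:gap}. Let $\Gamma_0$ be a subsurface group of $\Lambda\supset\Gamma(m)$.

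\subsection{Normalizations}
After a conjugation in $\SL_2(\Z)$, we may assume that $U^w\in\Gamma_0$ for some $w\ge1$. The set $\ell(\Gamma)$ is unchanged when $A$ is multiplied on either side by an element of $\Gamma$. Since $\Gamma_0$ is non-elementary, we may therefore assume that the first column of $A$ is nonzero. Write it as $gv$, with $g\ge1$ and $v$ primitive.

Choose a primitive vector $s=(s_1,s_2)$ with $s_2>0$ and $s_1/s_2\in\Gamma_0\infty$. Then the map
\[
T:\ z\longmapsto z+\det(s,z)\,s
\]
lies in $\SL_2(\Z)$, and $T^w\in\Gamma_0$. Let $S$ consist of the primes dividing $2mwgs_2$, together with those dividing $D$ if $D\ne0$. The \textbf{$S$-part} of a nonzero integer is its largest positive divisor composed of primes in $S$. Let $\overline\Gamma$ be the closure of $\Gamma$ in $\SL_2(\Z_S)$.

\begin{lemma}\label{lem:local}
For every $\tau\in\tr(\overline\Gamma A)$ there is $\gamma_*\in\Gamma$ such that $\gamma_*v=(a_*,c_*)$ satisfies $c_*\ne0$ and $\det(s,\gamma_*v)\ne0$, and
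\[
\tau\equiv\tr(\gamma_*A)\pmod{wge},
\]
where $e$ is the $S$-part of $c_*$.
\end{lemma}

\begin{proof}
Write $\tau=\tr(\gamma A)$ with $\gamma\in\overline\Gamma$. Since $\overline\Gamma$ is open, we may multiply each $p$-component of $\gamma$ on the left, independently, by an element near the identity.

Suppose that the $p$-component of $\gamma A$ is $\sm ab0d$, so that $a\ne0$. Left multiplication by $\sm u0x{1/u}$ produces the trace $ua+xb+d/u$ and the lower left entry $xa$. If $b=0$, take $u=1$ and $x\ne0$ small. If $b\ne0$, take $u$ near $1$ with $ua+d/u\ne a+d$, and $x=(a+d-ua-d/u)/b$. In both cases the trace is preserved and the lower left entry becomes nonzero.

We may thus assume that this entry is nonzero at every $p\in S$. Any $\gamma_*\in\Gamma$ close enough to $\gamma$ then has $c_*\ne0$ and satisfies the congruence. If $\det(s,\gamma_*v)=0$, replace $\gamma_*$ by $U^w\gamma_*$, which changes the trace by $wgc_*$.
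\end{proof}

The compact set $\tr(\overline\Gamma A)$ contains every admissible integer, and it is covered by finitely many of the classes in Lemma \ref{lem:local}. It is enough to prove Theorem \ref{thm:regular} for each class, and then take a common multiple of the resulting moduli $W$. Fix one class, and replace $A$ and $v$ by $\gamma_*A$ and $\gamma_*v$. We now consider only
\begin{equation}\label{eq:class}
t\equiv\tr A\pmod{wge}.
\end{equation}

\subsection{The orbit and its progressions}
Let $e'$ be the $S$-part of $\det(s,v)$, and put
\[
\mm=mwgee'\prod_{p\in S}p,\qquad\Gamma_1=\Gamma_0\cap\Gamma(\mm),\qquad W=\frac{\mm s_2e'}{e},\qquad W'=\frac{\mm s_2e}{e'} .
\]
The group $\Gamma_1$ has critical exponent $\delta$ and contains $U^\mm$ and $T^\mm$. For $x\in G$ write $xv=(a(x),c(x))$.

Every $z=(a,c)\in\Gamma_1v$ is congruent to $v$ modulo $\mm$. Hence
\[
n=c/e,\qquad\nu=\det(s,z)/e'
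\]
are integers with no prime factor in $S$. They are coprime because $z$ is primitive, and they determine $z$. In these coordinates,
\begin{equation}\label{eq:moves}
U^{\mm j}:(n,\nu)\mapsto(n,\ \nu-W'jn),\qquad T^{\mm j}:(n,\nu)\mapsto(n+Wj\nu,\ \nu).
\end{equation}

Put $f_t(x)=g^2x^2-tgx+D$.

\begin{lemma}\label{lem:represent}
Let $t$ satisfy \eqref{eq:class}. If $(a,en)\in\Gamma_1v$ and $f_t(a)\equiv0\pmod n$, then $t$ is represented.
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma_1$ and $\gamma A=\sm{ga}{b}{gen}{d}$. Since $\gamma\equiv I\pmod\mm$, we have $\ell(\gamma)\equiv t\pmod{wge}$. Modulo $n$, the number $ga$ is a unit and $gad\equiv D$. Hence $ga\,\ell(\gamma)\equiv g^2a^2+D\equiv ga\,t$. Thus $\ell(\gamma)\equiv t\pmod{wgen}$. It remains to note that $\ell(U^{wj}\gamma)=\ell(\gamma)+jwgen$.
\end{proof}

\section{Decomposition into Main Term and Error Term}\label{sec:decomp}

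Let $y$ be large, let $\eta$ satisfy \eqref{eq:eta}, and set
\[
X=y^k,\qquad Y=X^{4\eta},\qquad Z=XY .
\]
Fix a Lipschitz function $\omega_0:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define a weight on $G$ by
\[
\omega(x)=\omega_0\big(\|x\|/Z\big)\,\Big(1-\omega_0\big(2c(x)/X\big)\Big).
\]
It equals $1$ when $\|x\|\le Z$ and $c(x)\ge X$. It vanishes unless $\|x\|\le2Z$ and $c(x)\ge X/2$.

For $1\le i\le k$, let $\cQ_i$ be a set of primes in $(2^{i-1}y,2^iy]$. For each $p\in\bigcup_i\cQ_i$, let $\phi_p:(\Z/p\Z)^\times\to[0,B]$ be a function of mean $1$, where $B\ge1$. We write
\begin{equation}\label{eq:sum}
\sum_{p_1\in\cQ_1}\cdots\sum_{p_k\in\cQ_k}\ \sum_{\substack{\gamma\in\Gamma_1\\c(\gamma)=ep_1\cdots p_k}}\omega(\gamma)\prod_{i=1}^k\phi_{p_i}(a(\gamma))=\mathcal M+\mathcal E,
\end{equation}
where the main term $\mathcal M$ is the same sum with every $\phi_p$ replaced by $1$.

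\begin{proposition}\label{prop:mainterm}
For each large $y$ there is a reduced class $b_1$ modulo $W$ with the following property. Put $b_2=\dots=b_k=1$. If each $\cQ_i$ lies in the class $b_i$ modulo $W$ and $|\cQ_i|\ge y^{1-\eta}$, then
\[
\mathcal M\gg X^{2-108\eta}.
\]
\end{proposition}

\begin{proposition}\label{prop:error}
For all choices of the sets $\cQ_i$ and the functions $\phi_p$,
\[
\mathcal E\ll B^kX^{2+18\eta}y^{-1/2}.
\]
\end{proposition}

\section{Main Term Analysis: Proof of Proposition \ref{prop:mainterm}}\label{sec:mainterm}

We produce many pairs $(\nu,\ n\bmod\nu)$ from the orbit. We then show that most of these residue classes contain a product $p_1\cdots p_k$, which can be reached by the second move in \eqref{eq:moves}.

\subsection{Starting points}
Put $R=X^{1-50\eta}$. By \eqref{eq:LP}, the group $\Gamma_1$ has $\gg R^{2-2\eta}$ elements of norm at most $R$. By \eqref{eq:fibre}, only $O(R^{2-3\eta}\log R)$ of them have $|c|\le R^{1-3\eta}$. Among the others, each pair $(c,\ a\bmod c)$ comes from $O(R^{3\eta})$ vectors, and so from $O(R^{6\eta})$ matrices.

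We can therefore select a set $\mathcal B$ of these matrices such that
\[
|\mathcal B|\gg R^{2-8\eta}\ge X^{2-108\eta},
\]
the pairs $(c,\ a\bmod c)$ are distinct, $|c|>R^{1-3\eta}$, and $n=c/e$ lies in a single class $b_1$ modulo $W$. This class is reduced, and it does not depend on the sets $\cQ_i$.

\subsection{Removing small conductors}
For a Dirichlet character $\chi$, let
\[
F_i(\chi)=\frac1{|\cQ_i|}\sum_{p\in\cQ_i}\chi(p),\qquad F(\chi)=\prod_{i=1}^kF_i(\chi).
\]
By \eqref{eq:LS},
\begin{equation}\label{eq:LSsmall}
\sum_{f\le y^{1/2}}\ \sideset{}{^*}\sum_{\chi\bmod f}|F_i(\chi)|^2\ll y^\eta .
\end{equation}
Call a primitive character \textbf{bad} if its conductor $f$ has no prime factor in $S$, if $1<f\le y^{1/2}$, and if $|F_i(\chi)|>X^{-3\eta}$ for some $i$. There are $O(X^{6\eta}y^\eta)=O(X^{6.1\eta})$ bad characters. For each of them choose one prime factor of the conductor, and call these primes bad as well.

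Let $J=X^{13\eta}$ and $\gamma\in\mathcal B$. Since $(n,\nu)=1$, a bad prime divides $\nu-W'jn$ for at most one class of $j$. By Iwaniec's bound, there is $j\in(J,2J]$ for which $\nu-W'jn$ has no bad prime factor. Replace $\gamma$ by $U^{\mm j}\gamma$.

The new matrices have norm $O(JR)$, and their vectors $\gamma v$ are distinct. Their coordinates satisfy
\begin{equation}\label{eq:nusize}
|n|\ll X^{1-50\eta},\qquad X^{1-40\eta}\ll|\nu|\le V,\quad\text{where }V\asymp X^{1-37\eta}.
\end{equation}
Since $|n|=o(|\nu|)$, we obtain $|\mathcal B|$ distinct pairs $(\nu,\ n\bmod\nu)$.

\subsection{Few classes are missed}
Let $n'=p_1\cdots p_k$, with the $p_i$ independent and uniform in $\cQ_i$. Fix $1\le\nu\le V$. Say that a reduced class $x$ modulo $\nu$ is \textbf{missed} if it contains no value of $n'$.

Let $\chi^*$ be the primitive character inducing $\chi$, and let $\nu'$ be the largest divisor of $\nu$ coprime to $n'$. Then
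\begin{equation}\label{eq:orth}
\sum_{\chi\bmod\nu}\chi^*(n')\overline\chi(x)=\varphi(\nu')\,\mathbf 1_{n'\equiv x\ (\mathrm{mod}\ \nu')} .
\end{equation}
Let $P(x)=\sum_\chi F(\chi^*)\overline\chi(x)$ be the expectation of \eqref{eq:orth}. Let $P_1(x)\ge0$ be the part of this expectation that comes from $(n',\nu)>1$. The mean of $P_1$ over the reduced classes is the probability that $(n',\nu)>1$. This is $O(y^{\eta-1})$, because $\nu$ has at most $k$ prime factors exceeding $y$.

If $x$ is missed, then $P(x)=P_1(x)$, so either $P_1(x)\ge1/2$ or $|P(x)-1|>1/2$. By Markov's inequality and Parseval's identity, the proportion of missed classes is at most
\begin{equation}\label{eq:missed}
4\sum_{\substack{\chi\bmod\nu\\\chi\ne\chi_0}}|F(\chi^*)|^2+O(y^{\eta-1}).
\end{equation}

Now sum \eqref{eq:missed} over the $\nu\le V$ that have no bad prime factor and no prime factor in $S$. No bad character occurs, and a character of conductor $f$ occurs at most $V/f$ times. By \eqref{eq:LSsmall} and $k\ge10$, the conductors $f\le y^{1/2}$ contribute
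\[
\ll VX^{-3\eta(2k-2)}y^\eta\ll VX^{-53\eta}.
\]
By \eqref{eq:LS}, the conductors $Q<f\le2Q$ contribute
\[
\ll\frac VQ\cdot\frac{Q^2+X}{\prod_i|\cQ_i|}\ll VX^\eta\Big(\frac QX+\frac1Q\Big).
\]
We sum this dyadically over $y^{1/2}\le Q\le V$, noting that $y^{-1/2}\le X^{-37\eta}$ by \eqref{eq:eta}. The sum of \eqref{eq:missed} is therefore $O(VX^{-36\eta})$. Hence the number of missed pairs $(\nu,x)$, with either sign of $\nu$, is
\[
\ll V^2X^{-36\eta}\ll X^{2-110\eta}=o(|\mathcal B|).
\]

\subsection{Conclusion}
For at least half of our matrices, there is thus a value $n'\equiv n\pmod\nu$. Also $n'\equiv b_1\equiv n\pmod W$, and $(W,\nu)=1$. So $n'=n+Wj'\nu$, where $|j'|\ll X^{40\eta}$ by \eqref{eq:nusize}.

Multiply on the left by $T^{\mm j'}$. The resulting element of $\Gamma_1$ has $c=en'\ge X$ and norm $O(X^{40\eta}JR)=O(X^{1+3\eta})$, so its weight $\omega$ equals $1$. These elements are distinct, because the pair $(\nu,\ n\bmod\nu)$ is unchanged. This proves Proposition \ref{prop:mainterm}.\qed

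\section{Setup for Error Term Analysis: A Uniform Spectral Gap}\label{sec:gap}

In this section all implied constants are absolute. Let $\Gamma(L)\subset\Lambda'\subset\SL_2(\Z)$, and let $\Delta<\Lambda'$. Suppose that there is a closed convex $\Delta$-invariant set $K\subset\HH$, with nonempty interior, such that
\begin{equation}\label{eq:embed2}
\lambda K^\circ\cap K^\circ=\emptyset\qquad\text{for all }\lambda\in\Lambda'\setminus\Delta .
\end{equation}
Let $\rho$ be the left regular representation of $\Lambda'$ on the space $\cH$ of functions of mean zero on $\Lambda'/\Gamma(L)$, with the $\ell^2$ norm. It has no nonzero invariant vector.

\begin{lemma}\label{lem:gap}
Let $u:\HH\to\cH$ be smooth and compactly supported modulo $\Delta$, with $u(\gamma z)=\rho(\gamma)u(z)$ for $\gamma\in\Delta$. Then
\[
\int_{\Delta\backslash\HH}|u|^2\le4000\int_{\Delta\backslash\HH}|\nabla u|^2 .
\]
\end{lemma}

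\begin{proof}
We use a Hardy inequality near the boundary of $K$ and outside it, and Selberg's theorem inside. Let $\sigma$ be the signed distance to $\partial K$, positive outside $K$. If $K=\HH$, take $\sigma=-\infty$ and omit the next two paragraphs.

By convexity, $\sigma$ is the supremum of the corresponding signed distances for the half-planes containing $K$. For a half-plane, the Laplacian acts on functions of $\sigma$ by $f\mapsto f''+(\tanh\sigma)f'$, so
\[
\Phi=\int_\sigma^\infty\frac{dx}{\cosh x}
\]
is harmonic. For $K$ itself, $\Phi$ is therefore an infimum of harmonic functions. It is positive, locally Lipschitz, superharmonic and $\Delta$-invariant.

Consequently $\int\nabla\Phi\cdot\nabla(|u|^2/\Phi)\ge0$, where all integrals are over $\Delta\backslash\HH$. By Cauchy--Schwarz,
\[
\int|u|^2\frac{|\nabla\Phi|^2}{\Phi^2}\le4\int|\nabla u|^2 .
\]
Almost everywhere, $\Phi/|\nabla\Phi|=\Phi\cosh\sigma\le1+\exp(-2\sigma)$. This is less than $9$ when $\sigma\ge-1$, and so
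\begin{equation}\label{eq:hardy}
\int_{\sigma\ge-1}|u|^2\le324\int|\nabla u|^2 .
\end{equation}

Let $\vartheta=\min(1,\max(0,-\sigma))$. By \eqref{eq:embed2}, the function $\vartheta u$ on $K$ extends to a Lipschitz function on $\HH$ that is $\rho$-equivariant under $\Lambda'$ and vanishes outside $\Lambda'K^\circ$. The extension is $\Gamma(L)$-invariant. Its mean over $\Gamma(L)\backslash\HH$ is fixed by $\rho(\Lambda')$, and hence is zero. Applying \eqref{eq:selberg} to each coordinate, and then \eqref{eq:hardy}, we get
\[
\frac3{16}\int|\vartheta u|^2\le\int|\nabla(\vartheta u)|^2\le2\int|\nabla u|^2+2\int_{\sigma\ge-1}|u|^2\le650\int|\nabla u|^2 .
\]
Since $\vartheta=1$ where $\sigma<-1$, and $650\cdot16/3+324<4000$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:twisted}
Let $\gamma_0\in\SL_2(\Z)$. Let $\Psi$ be a function on $\Gamma(L)\backslash\Lambda'\gamma_0$ of mean zero, with $|\Psi|\le1$. Let $\Omega:G\to[0,1]$ be supported on $\|x\|\le R$. Suppose that $|\Omega(x_1^{-1}xx_2)-\Omega(x)|\le M\epsilon$ whenever $x_1,x_2$ lie within $\epsilon\le1/10$ of the identity. Then
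\[
\sum_{\gamma\in\Delta\gamma_0}\Omega(\gamma)\Psi(\gamma)\ll(M+L^{3/2})R^{2-\kappa}.
\]
\end{proposition}

\begin{proof}
We may assume that $R$ is large. Let $\pi$ be the representation of $G$ induced from $\rho|_\Delta$. It acts by right translation on the functions $f:G\to\cH$ that satisfy $f(\gamma x)=\rho(\gamma)f(x)$ for $\gamma\in\Delta$ and are square integrable on $\Delta\backslash G$. By Lemma \ref{lem:gap}, it satisfies \eqref{eq:decay}.

Let $\xi\in\cH$ be the indicator function of the identity minus its mean, and let $\xi'(\lambda)=\overline{\Psi(\lambda\gamma_0)}$. Then
\[
\Psi(\lambda\gamma_0)=\langle\rho(\lambda)\xi,\xi'\rangle,\qquad|\xi|\,|\xi'|\le L^{3/2}.
\]
Let $\beta\ge0$ be a standard smooth bump function of integral $1$, supported within $\epsilon=R^{-\kappa}$ of the identity. Put
\[
f(x)=\sum_{\gamma\in\Delta}\beta(\gamma_0^{-1}\gamma^{-1}x)\rho(\gamma)\xi,\qquad f'(x)=\sum_{\gamma\in\Delta}\beta(\gamma^{-1}x)\rho(\gamma)\xi' .
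\]
The terms of each sum have disjoint supports, because $\SL_2(\Z)$ is discrete. Hence $\mathcal S(f)\mathcal S(f')\ll L^{3/2}\epsilon^{-5}$, uniformly in $\gamma_0$.

Unfolding gives
\[
\int_G\Omega(x)\langle\pi(x)f,f'\rangle\,dx=\sum_{\gamma\in\Delta\gamma_0}\Psi(\gamma)\iint\beta(x_1)\beta(x_2)\,\Omega(x_1^{-1}\gamma x_2)\,dx_1\,dx_2 .
\]
Only $O(R^2)$ elements of $\SL_2(\Z)$ contribute, so the right side differs from the desired sum by $O(M\epsilon R^2)$. By \eqref{eq:decay}, the left side is $O(L^{3/2}\epsilon^{-5}R^{2-6\kappa})$.
\end{proof}

\section{Error Term Analysis: Proof of Proposition \ref{prop:error}}\label{sec:error}

We replace the functions $\phi_{p_i}$ by $1$, one index at a time. Each step reduces to correlations between two primes, in the manner of the K\'atai--Bourgain--Sarnak--Ziegler criterion \cite{BSZ}.

\subsection{Cauchy--Schwarz}
Put $\psi_p=\phi_p-1$. This function has mean zero on $(\Z/p\Z)^\times$, and $|\psi_p|\le B$. We have
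\[
\prod_i\phi_{p_i}-1=\sum_i\psi_{p_i}\prod_{i'<i}\phi_{p_{i'}},
\]
which gives a decomposition $\mathcal E=\sum_i\mathcal E_i$. Fix $i$. For every $n\ge1$ and every class $u$ modulo $n$, define
\[
\mathcal T(n,u)=\sum_{p\in\cQ_i}\ \sum_{\substack{\gamma\in\Gamma_1,\ c(\gamma)=epn\\a(\gamma)\equiv u\ (\mathrm{mod}\ n)}}\omega(\gamma)\psi_p(a(\gamma)).
\]
Then $\mathcal E_i$ is a linear combination of $O((X/y)^2)$ of these numbers, with coefficients at most $B^{k-1}$. Therefore
\begin{equation}\label{eq:CS}
|\mathcal E_i|^2\ll B^{2k-2}(X/y)^2\sum_{n\ge1}\ \sum_{u\bmod n}\mathcal T(n,u)^2 .
\end{equation}
Expand the square as a sum over $(p,\gamma)$ and $(p',\gamma')$, and write $\gamma v=(a,c)$ and $\gamma'v=(a',c')$. On the support of the weights we have $n\gg X/y$. Hence $a'=a+jn$ with $|j|\ll yY$.

\subsection{The terms $p=p'$}
For each of the $O(y)$ primes $p$, there are $O(Z^2/y)$ choices of $(a,c)$ and $O(yY)$ choices of $j$. By \eqref{eq:fibre}, there are then $O(Y)$ choices for each of $\gamma$ and $\gamma'$. These terms contribute
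\begin{equation}\label{eq:diag}
\ll B^2yY^5X^2 .
\end{equation}

\subsection{The terms $p\ne p'$: reduction to cosets}
The relation between $\gamma$ and $\gamma'$ is
\begin{equation}\label{eq:hecke}
\gamma'v=h\gamma v,\qquad h=\begin{pmatrix}1&j/(ep)\\0&p'/p\end{pmatrix}.
\end{equation}
Conversely, \eqref{eq:hecke} forces $p\mid c$, so that $n=c/(ep)$ is an integer.

The matrix $h'=\gamma'^{-1}h\gamma$ fixes $v$. Choose $\gamma_v\in\SL_2(\Z)$ with first column $v$. Then
\[
\gamma_v^{-1}h'\gamma_v=\begin{pmatrix}1&j'/(ep)\\0&p'/p\end{pmatrix}\qquad\text{with }j'\in\Z .
\]
Compare the second columns in $h\gamma\gamma_v=\gamma'h'\gamma_v$. Since $\|h\|\ll Y$ and $|\gamma'v|\gg X$, we find that $|j'|\ll yY^2$. So there are $O(y^4Y^3)$ quadruples $(p,p',j,j')$.

Fix one quadruple. The set of $\gamma\in\Gamma_1$ with $h\gamma h'^{-1}\in\Gamma_1$ is either empty or a coset $\Delta\gamma_0$, where
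\[
\Delta=\Gamma_1\cap h^{-1}\Gamma_1h\ \subset\ \Lambda':=\Gamma(\mm)\cap h^{-1}\Gamma(\mm)h .
\]
The contribution of the quadruple is $\sum_{\gamma\in\Delta\gamma_0}\Omega(\gamma)\Psi(\gamma)$, with
\[
\Omega(x)=\omega(x)\,\omega(hxh'^{-1}),\qquad\Psi(\gamma)=\psi_p(a)\psi_{p'}(a').
\]
Here $(a,c)=\gamma v$ and $(a',c')=h\gamma v$. The function $\Psi$ is defined on all of $\Lambda'\gamma_0$. Indeed, on this coset both vectors are integral and primitive, and $pc'=p'c$. So $p\mid c$ and $p'\mid c'$, and $a,a'$ are units modulo $p,p'$ respectively.

\subsection{Checking the hypotheses of Proposition \ref{prop:twisted}}
\emph{The convex set.} Take $K=C\cap h^{-1}C$, which is $\Delta$-invariant. Since $U^w\in\Gamma_0$, the set $C$ contains a horoball at $\infty$. So does $K$, because $h$ fixes $\infty$. Suppose that $\lambda\in\Lambda'$ and that $\lambda K^\circ$ meets $K^\circ$. Then \eqref{eq:embed} applies to both $\lambda$ and $h\lambda h^{-1}$, and shows that both lie in $\Gamma_0\cap\Gamma(\mm)=\Gamma_1$. Thus $\lambda\in\Delta$, and \eqref{eq:embed2} holds.

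\emph{The level.} The integer matrix $\tilde h=eph=\sm{ep}{j}{0}{ep'}$ has determinant $e^2pp'$, and
\begin{equation}\label{eq:conj}
h\lambda h^{-1}=I+\frac{\tilde h(\lambda-I)\operatorname{adj}(\tilde h)}{e^2pp'} .
\end{equation}
Let $L=\mm e^2p^2p'^2\ll y^4$. If $\lambda\in\Gamma(L)$, then $h\lambda h^{-1}\equiv I\pmod{\mm pp'}$. Hence $\Gamma(L)\subset\Lambda'$, and $\Psi$ is left $\Gamma(L)$-invariant.

\emph{The mean of $\Psi$.} For each unit $x$ modulo $p$, choose $\lambda_x\in\SL_2(\Z)$ with
\[
\lambda_x\equiv\sm x00{x^{-1}}\pmod p,\qquad\lambda_x\equiv I\pmod{\mm e^2p'^2}.
\]
Modulo $p$, the image of $\operatorname{adj}(\tilde h)$ is the line through $(1,0)$. This line is mapped into itself by $\lambda_x-I$ and is killed by $\tilde h$. So \eqref{eq:conj} shows that $h\lambda_xh^{-1}$ is integral and congruent to $I$ modulo $\mm p'$. In particular $\lambda_x\in\Lambda'$.

Left multiplication by $\lambda_x$ therefore multiplies $a$ by $x$ modulo $p$, and fixes $a'$ modulo $p'$. It follows that $\sum_x\Psi(\lambda_x\gamma)=0$ for every $\gamma\in\Lambda'\gamma_0$. Thus $\Psi$ has mean zero.

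\emph{The weight.} The function $\omega$ is $O(1/X)$-Lipschitz for the Frobenius norm. Also $\|h\|\ll Y$ and $\|h'^{-1}\|\ll Y^2$. Hence we may take $R=2Z$ and $M\ll Y^4$.

\subsection{Conclusion}
Apply Proposition \ref{prop:twisted} to $\Psi/B^2$. By \eqref{eq:k} we have $y^{10}\le X^\kappa$, so the terms with $p\ne p'$ contribute
\[
\ll y^4Y^3\cdot B^2(Y^4+y^6)Z^{2-\kappa}\ll B^2y^{10}Y^9X^{2-\kappa}\le B^2Y^9X^2 .
\]
Together with \eqref{eq:CS} and \eqref{eq:diag}, this gives $|\mathcal E_i|^2\ll B^{2k}Y^9X^4/y$. Since $Y^{9/2}=X^{18\eta}$, Proposition \ref{prop:error} follows.\qed

\section{The Sieve: Proof of Theorem \ref{thm:regular}}\label{sec:sieve}

Let $N$ be large and $y=(\log N)^\alpha$. Let $E$ be the set of regular $t\in\mathfrak E(N)$ satisfying \eqref{eq:class}, and assume that it is nonempty. With $b_i$ as in Proposition \ref{prop:mainterm}, let $\cP_i$ be the set of primes $p\equiv b_i\pmod W$ in $(2^{i-1}y,2^iy]$. Put $\cP=\bigcup_i\cP_i$. Each $\cP_i$ has $\asymp y/\log y$ elements.

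\subsection{Passing to a subset with nearly independent residues}
Let $t$ be uniform in $E$, and let $q_1,q_2,\dots$ be independent and uniform in $\cP$. With $H$ denoting Shannon entropy, put
\[
H_j=\mathbb E_{q_1,\dots,q_{j+1}}\,H\big(t\bmod q_{j+1}\ \big|\ t\bmod q_1,\dots,t\bmod q_j\big).
\]
This sequence is non-increasing and lies in $[0,\log(2^ky)]$. Let $r=\lceil X^{233\eta}\rceil$. By telescoping, some $j<r$ satisfies $H_j-H_{j+k}\le k\log(2^ky)/r$.

Condition on $t$ modulo $q_1,\dots,q_j$. Consider the relative entropy of the joint law of $t$ modulo $q_{j+1},\dots,q_{j+k}$ with respect to the product of its marginals. By the chain rule, its average is
\[
kH_j-(H_j+\dots+H_{j+k-1})\le k(H_j-H_{j+k})\ll\frac{\log y}r .
\]
Fix $q_1,\dots,q_j$ so that this bound persists. The residues modulo these primes divide $E$ into at most $(2^ky)^r$ fibres. By Markov's inequality, fibres of total mass at least $1/2$ satisfy the same bound with the constant doubled. One of them, say $E'$, has
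\begin{equation}\label{eq:fibresize}
|E'|\ge\frac{|E|}{4(2^ky)^r}.
\end{equation}

For $t$ uniform in $E'$, let $\mu_p$ be the law of $t\bmod p$. For $\mathbf p=(p_1,\dots,p_k)$, let $\mu_{\mathbf p}$ be the joint law. The set $\prod_i\cP_i$ makes up a proportion $\gg1$ of $\cP^k$. So Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
\mathbb E_{\mathbf p\in\prod_i\cP_i}\ \big\|\mu_{\mathbf p}-\mu_{p_1}\otimes\dots\otimes\mu_{p_k}\big\|_1\ll\Big(\frac{\log y}r\Big)^{1/2}=o(X^{-116\eta}).
\end{equation}

We claim that $|E'|<y$. By \eqref{eq:fibresize}, this gives $|E|\le\exp(X^{240\eta})$, which is the theorem. Suppose to the contrary that $|E'|\ge y$.

\subsection{The marginals are spread out}
The difference of two distinct elements of $E'$ has $O(\log N)$ prime factors. Hence
\begin{equation}\label{eq:gallagher}
\sum_{p\in\cP}\ \sum_{b\bmod p}\mu_p(b)^2\ll\frac{|\cP|}{|E'|}+\log N\ll\log N .
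\end{equation}
Call a class $b$ modulo $p$ \textbf{good} if $f_b$ has a nonzero root modulo $p$ and $\mu_p(b)\le(\log N)^2/p$. Let $m_p$ be the $\mu_p$-measure of the good classes.

By \eqref{eq:gallagher}, the classes that fail the second condition have total measure $O(y/\log N)=o(|\cP_i|)$, summed over $p\in\cP$. Every $t\in E'$ is regular. So the average of $m_p$ over $\cP_i$ is at least $1/3-o(1)\ge1/4$, and the set
\[
\cQ_i=\{p\in\cP_i:\ m_p\ge1/8\}
\]
has at least $|\cP_i|/8\ge y^{1-\eta}$ elements.

For $p\in\cQ_i$ and each good $b$, choose a nonzero root $x_p(b)$ of $f_b$. The root determines $b$, so we may define
\[
\phi_p(x_p(b))=\frac{(p-1)\mu_p(b)}{m_p},
\]
and $\phi_p=0$ on the remaining units. This function has mean $1$. It is bounded by $B=8(\log N)^2$, and $B\le y^{1/(4k)}$ because $\alpha\ge10k$.

By Propositions \ref{prop:mainterm} and \ref{prop:error}, we have $\mathcal M\gg X^{2-108\eta}$ and $\mathcal E\ll X^{2+18\eta}y^{-1/4}$. Since $126k\eta<1/4$, the sum \eqref{eq:sum} satisfies
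\begin{equation}\label{eq:lower}
\mathcal M+\mathcal E\gg X^{2-108\eta}.
\end{equation}

\subsection{The contradiction}
Let $\mathbf p\in\prod_i\cQ_i$ and $n=p_1\cdots p_k$. Let $\mathcal F_{\mathbf p}$ be the set of tuples $(t_1,\dots,t_k)$ of good classes for which there exists $(a,en)\in\Gamma_1v$ with $a\equiv x_{p_i}(t_i)\pmod{p_i}$ for all $i$. No element of $E'$ is represented, so Lemma \ref{lem:represent} gives
\[
\mu_{\mathbf p}(\mathcal F_{\mathbf p})=0 .
\]

On the other hand, $\mu_p(b)\ge\phi_p(x_p(b))/(8p)$ for good $b$. By \eqref{eq:fibre}, each class $a\bmod n$ arises from $O(Y^2)$ matrices $\gamma$ with $c(\gamma)=en$ and $\omega(\gamma)\ne0$. Therefore
\[
(\mu_{p_1}\otimes\dots\otimes\mu_{p_k})(\mathcal F_{\mathbf p})\gg\frac1{XY^2}\sum_{\substack{\gamma\in\Gamma_1\\c(\gamma)=en}}\omega(\gamma)\prod_i\phi_{p_i}(a(\gamma)).
\]
Sum over $\mathbf p$, apply \eqref{eq:lower}, and divide by $\prod_i|\cP_i|\ll X$. We find that the left side of \eqref{eq:pinsker} is $\gg X^{-116\eta}$. This contradiction proves Theorem \ref{thm:regular}.\qed

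\section{Split Primes: Proof of Lemma \ref{lem:irregular}}\label{sec:irregular}

If $D=0$, every prime not dividing $t$ is split. So for large $N$, every $t$ with $0<|t|\le N$ is regular.

Now let $D\ne0$, and discard the values with $t^2=4D$. Write $t^2-4D=ux^2$ with $u$ squarefree. Each $u$ arises from $O_D(\log N)$ values $|t|\le N$. For $u\le1$ this is clear. For $u>1$, the number $t+x\sqrt u$ generates one of $O_D(1)$ ideals of norm $4|D|$, and the fundamental unit is at least $(1+\sqrt5)/2$.

Let $\chi_u$ be the primitive character attached to $\mathbb Q(\sqrt u)$. Its conductor is $O(N^2)$. A large prime with $\chi_u(p)=1$ is split for $t$, and only $O(\log N)$ primes have $\chi_u(p)=0$. Hence, if $t$ is not regular, then
\begin{equation}\label{eq:bias}
\Big|\sum_{p\in\cP'}\chi_u(p)\Big|\ge\frac{|\cP'|}4
\end{equation}
for one of the $O(1)$ sets of primes $\cP'$ in the definition of regularity. Each of these has $|\cP'|\asymp y/\log y$.

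Under GRH, the sum in \eqref{eq:bias} is $O(y^{1/2}(\log N)^2)$ unless the conductor of $\chi_u$ divides $W$; see \cite[Theorem 5.15]{IK}. So only $O(1)$ values of $u$ occur.

Without GRH, we use Linnik's argument for the least non-residue (see \cite[\S7.4]{IK}). Let $r$ be the least integer with $y^r\ge N^4$. The $r$-th power of the sum in \eqref{eq:bias} is a character sum of length $(2^ky)^r$, and the squares of its coefficients add up to at most $r!\,|\cP'|^r$. By \eqref{eq:LS}, the number of $u$ satisfying \eqref{eq:bias} is
\[
\ll(2^ky)^r\,r!\,|\cP'|^r\Big(\frac4{|\cP'|}\Big)^{2r}\le\big(O(\log N)\big)^r=N^{4/\alpha+o(1)} .
\]
This proves the lemma.\qed

\appendix

\section{Proof of Corollary \ref{cor:lengths}}\label{app:cor}

By Theorem \ref{thm:main}, it is enough to show that every trace of $\Lambda$ is admissible for $\Gamma$. We show that $\Gamma$ maps onto $\Lambda/\Gamma(L)$ whenever $\Gamma(L)\subset\Lambda$.

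Suppose that the image is a proper subgroup. Its indicator function, minus the mean, is then a nonzero vector $\xi\in\cH$ fixed by $\Gamma$. Apply Lemma \ref{lem:gap} with $\Lambda'=\Lambda$, $\Delta=\Gamma$ and $K=C$ to the functions $u=u_0\xi$, where $u_0$ is a scalar function on $\Gamma\backslash\HH$. We obtain $\delta(1-\delta)\ge1/4000$. This is impossible, since $1-\delta<\eta_0<1/4000$.\qed

\section{An Example}\label{app:ex}

Let $p\equiv11\pmod{60}$ be a large prime, and let $\Lambda$ be the group of matrices in $\SL_2(\Z)$ that are upper triangular modulo $p$. The surface $\Lambda\backslash\HH$ has no cone points. Since $5$ is a square modulo $p$, the group $\Lambda$ has two conjugacy classes of trace $3$. Each of the corresponding closed geodesics crosses two edges of the Farey tessellation. Cut the surface along these edges, of which there are at most four. Let $\Gamma$ be the group of the piece containing the cusp $\infty$.

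A lift of a cut edge has the form $\sm abcd(0,\infty)$, where $p$ divides one of the nonzero numbers $c^2\pm cd-d^2$. Hence $|cd|\gg p^{1/2}$, and the lift has height $O(p^{-1/2})$. So our piece contains an embedded horoball of area $\gg p^{1/2}$, and $U\in\Gamma$.

The cusps have width at most $p$, so the unit neighbourhood of the cuts has area $O(\log p)$. Consider the function equal to $\min(1,\text{distance to the cuts})$ on the piece, and to zero on the rest of $\Gamma\backslash\HH$. Its Rayleigh quotient is $O(p^{-1/2}\log p)$. Therefore $\delta\to1$ as $p\to\infty$, and $\Gamma$ is a subsurface group of infinite index to which Corollary \ref{cor:lengths} applies.

The integer $3$ is not a trace of $\Gamma$, but it is admissible by Appendix \ref{app:cor}. In particular, finitely many of the progressions in Lemma \ref{lem:represent} can never cover the admissible integers: they always leave uncovered a whole residue class containing $3$.

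\end{document}
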